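\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{fullpage,lmodern,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}
\DeclareFontFamily{U}{mathx}{}
\DeclareFontShape{U}{mathx}{m}{n}{<-> mathx10}{}
\DeclareSymbolFont{mathx}{U}{mathx}{m}{n}
\DeclareMathAccent{\widecheck}{0}{mathx}{"71}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{MO}{Theorem M0}
\newtheorem*{MI}{Theorem M1}
\newtheorem*{MII}{Theorem M2}
\newtheorem*{MIII}{Theorem M3}
\newtheorem*{MIV}{Theorem M4}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\newcommand{\ck}{\widecheck}
\newcommand{\g}{\mathbf g}
\newcommand{\K}{\mathbf K}
\newcommand{\Db}{\underline D}
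\newcommand{\Xb}{\underline X}
\newcommand{\Bb}{\underline B}
\newcommand{\etab}{\underline\eta}
\newcommand{\mub}{\underline\mu}
\newcommand{\taub}{\underline\tau}
\newcommand{\kab}{\underline\kappa}
\newcommand{\omb}{\underline\omega}
\newcommand{\pp}{\mathfrak p}
\newcommand{\ppb}{\underline{\mathfrak p}}
\newcommand{\OO}{\mathcal O}
\newcommand{\OOb}{\underline{\mathcal O}}
\newcommand{\RR}{\mathcal R}
\newcommand{\NN}{\mathcal N}
\newcommand{\MM}{\mathcal M}
\newcommand{\KK}{\mathcal K}
\newcommand{\DD}{\mathcal D}
\newcommand{\II}{\mathcal I}
\newcommand{\JJ}{\mathcal J}
\newcommand{\Lie}{\mathcal L}
\newcommand{\Ss}{\mathbb S^2}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ep}{\epsilon}
\newcommand{\si}{\sigma}
\newcommand{\Si}{\Sigma}
\newcommand{\La}{\Lambda}
\newcommand{\pr}{\partial}
\newcommand{\nab}{\nabla}
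\newcommand{\les}{\lesssim}

\begin{document}
\title{Kerr stability in external regions for rough data without decay}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Shen \cite{ShenKerr} proved that Kerr is stable outside an outgoing null cone far from the black hole, for perturbations decaying faster than $r^{-1}$. We prove stability outside any cone of the standard outgoing foliation of the Kerr exterior, for all $|a|\le M$ and for perturbations which need not decay. The only smallness assumption is a scale invariant bound for the local energy of the perturbation and of four of its rotational derivatives. In particular the initial curvature may be arbitrarily large and may grow at infinity, which is not allowed by earlier stability theorems even for Minkowski space. The decay assumption is optimal: for $a=0$, if the perturbation is permitted to grow at any rate, there are data for which no external region has complete outgoing cones.

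\medskip
\noindent\textbf{Keywords.} Double null foliation, Kerr stability, borderline decay, renormalized Bianchi equations, low regularity.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Einstein vacuum equations and the Cauchy problem}
We study Lorentzian metrics $\g$ in dimension four with $\mathbf{Ric}(\g)=0$. Vacuum initial data consist of a Riemannian $3$--manifold $(\Si,g)$ and a symmetric $2$--tensor $k$ such that
\[
R_g=|k|^2-(\tr k)^2,\qquad \dv k=d\tr k .
\]
Smooth vacuum data have a unique maximal globally hyperbolic development \cite{CB,CBG}.

\subsection{External regions of Kerr}
Fix a Kerr metric $\g_K$ with $M>0$ and $|a|\le M$. Let $t$ be the Boyer--Lindquist time and $r_*$ the tortoise coordinate of Pretorius and Israel \cite{PI}. The functions $t\pm r_*$ are optical, and $r_*$ runs from $-\infty$ at the horizon to $+\infty$. For an \emph{arbitrary} $r_0\in\mathbb R$ we put
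\[
\Si_0:=\{t=0,\ r_*\ge r_0\},\qquad r:=r_*-r_0+2 .
\]
We identify $\Si_0$ with $\{y\in\mathbb R^3:|y|=r\ge2\}$ and write $(g_K,k_K)$ for the Kerr data. The future domain of dependence of $\Si_0$ is called an \emph{external region}. As $r_0\to-\infty$, these regions exhaust the part $t\ge0$ of the domain of outer communication. We also allow $M=a=0$, with $r_*$ the Euclidean radius and $r_0>0$.

Following \cite{ShenKerr}, decay is measured by an index $s$ and regularity by an index $q$:
\begin{equation}\label{sq}
\pr^\alpha(g-g_K)=O\big(r^{-\frac{s-1}2-|\alpha|}\big),\ \ |\alpha|\le q+1,\qquad
\pr^\alpha(k-k_K)=O\big(r^{-\frac{s+1}2-|\alpha|}\big),\ \ |\alpha|\le q .
\end{equation}
The value $s=1$ is scale invariant and gives no decay of $g-g_K$.

\subsection{Previous works}
After the proof of the stability of Minkowski space by Christodoulou and Klainerman \cite{CK}, the exterior of an outgoing cone was treated in a double null foliation by Klainerman and Nicol\`o \cite{KN}. Caciotta and Nicol\`o \cite{CN} proved the analogous result for Kerr when $s>7$. Shen improved it as follows.

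\begin{theorem}[Shen \cite{ShenKerr}]\label{shen}
Let $|a|\le M$, $s>3$, and let $R_0$ satisfy $M/R_0\ll1$. Consider vacuum data outside the ball of radius $R_0$ which differ from Kerr data by $\ep_0\ll M/R_0$, in weighted norms of index $s$ containing two derivatives, in all directions, of the Ricci coefficients and of the curvature. Then their development has a double null foliation with complete outgoing cones and stays $O(\ep_0)$--close to Kerr.
\end{theorem}

Slower decay has been studied near Minkowski space. Global stability holds for $s=2$ by Bieri \cite{Bieri}, and for $s>1$ by Shen \cite{ShenMin} and Luk, Oh and Warnick \cite{LOW}. At $s=1$, Shen proved exterior stability under \eqref{sq} with $q=3$ \cite{ShenExt}, and global stability with $q=2$ under an additional square integrability condition \cite{ShenGlob}. In \cite{ShenGlob} he also showed, by rescaling data which form a trapped surface, that global stability fails for $s<1$. Data with $s=1$ are constructed in \cite{SW,ChenK}.

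For $|a|<M$, stability of the entire Kerr exterior is now known for data with faster decay. After the slowly rotating case \cite{KS}, it was proved by Hintz \cite{Hintz} for perturbations given by a finite polyhomogeneous expansion plus $O(r^{-3-\de})$, and by Szeftel \cite{Szeftel} for $O(r^{-3/2-\de})$ perturbations.

All these theorems require the perturbation of the curvature to be small. Luk and Rodnianski \cite{LR1,LR2} found that the \emph{local} characteristic problem can be solved without control of the curvature components $\alpha,\underline\alpha$, if one has angular regularity. Angelopoulos \cite{Ang} used their method to construct singular solutions of characteristic problems containing a portion of null infinity. For smooth characteristic data, see Li and Zhu \cite{LZ}.

\subsection{Rough version of the main theorem}
Let $O^I$ denote products of $|I|$ rotation vectorfields. Acting on Cartesian components, we define
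\begin{equation}\label{Is}
\II_s^2:=\sup_{R\ge2}R^{s-2}\sum_{|I|\le4}\int_{R\le r\le2R}\Big(|\pr O^I(g-g_K)|^2+|O^I(k-k_K)|^2+r^{-2}|O^I(g-g_K)|^2\Big)dy .
\end{equation}
We also let $\JJ_s$ be the best constant in \eqref{sq} for $q=3$.

\begin{theorem}[Main theorem, first version]\label{first}
Let $|a|\le M$, let $r_0$ be arbitrary, and let $s\ge1$. There are $\ep_*,C>0$ with the following property. If $(\Si_0,g,k)$ is a smooth vacuum data set with $\min(\II_s,\JJ_s)\le\ep_0\le\ep_*$, then:
\begin{itemize}
\item its future development is covered by a smooth double null foliation $(u,v)$, $u\le-1$, $u+v\ge0$, and all outgoing cones $C_u$ are future complete;
\item the metrics of the spheres of this foliation agree with those of Kerr up to a relative error $C\ep_0|u|^{-\frac{s-1}2}$, and the other quantities obey the estimates of Theorem \ref{main}.
\end{itemize}
\end{theorem}

The next result shows that the range $s\ge1$ cannot be enlarged, and that the rotations cannot be deleted from \eqref{Is}.

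\begin{theorem}\label{sharp}
Let $a=0$, and let $M\ge0$ and $r_0$ be arbitrary. Let $n\in\mathbb N$, $\ep>0$, and let $f\ge1$ be any function with $f(r)\to\infty$. There is a smooth vacuum data set $(\Si_0,g,0)$ such that:
\begin{enumerate}
\item $r^{|\alpha|}|\pr^\alpha(g-g_K)|\le\ep f(r)$ for $|\alpha|\le n$;
\item the term $|I|=0$ of $\II_1$ is at most $\ep$;
\item if $\varrho\to+\infty$ is any smooth function without critical points outside a compact set, then there are level sets of $\varrho$, arbitrarily far out, whose outgoing null cones are not smooth and complete.
\end{enumerate}
\end{theorem}

For $s<1$, apply this with $f=r^c$, $0<c<\frac{1-s}2$. In contrast to the example in \cite{ShenGlob}, discarding a larger compact set does not help.

We compare Theorem \ref{first} with earlier results.
\begin{enumerate}
\item The conditions $s>3$ and $M/R_0\ll1$ of Theorem \ref{shen} are removed. Extremal Kerr is included, and the inner cone may be as close to the horizon as we wish.
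\item The norm $\II_s$ contains one radial derivative of $g$ and none of $k$. It does not control the curvature, even in $L^2_{loc}$. Appendix \ref{appex} gives data with small $\II_1$ whose curvature is unbounded. To our knowledge, stability under such an assumption is new also for $M=0$.
\item For $M=0$, the alternative $\JJ_1\le\ep_0$ is the hypothesis of \cite{ShenExt}. Under that hypothesis, complete cones near Kerr could also be obtained by evolving for a long finite time and then applying \cite{ShenExt}. This argument is not available for $\II_s$, and does not by itself give bounds proportional to $\ep_0$.
\end{enumerate}

\begin{remark}
The constants depend on $r_0$. We prove nothing uniform as $r_0\to-\infty$, so stability of the whole Kerr exterior for these data remains open. For $s>3$ we do not recover the stronger $r$--weights obtained in \cite{ShenKerr} for regular data, and we use three angular derivatives of the Ricci coefficients, as in \cite{ShenExt}, instead of two. We do not claim that this number is optimal. The data are always smooth, and only their size is measured in a rough norm.
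\end{remark}

The proof combines several known devices. We subtract the Kerr values in double null coordinates, as in \cite{CN,DL,ShenKerr}. As in \cite{ShenExt}, both optical functions are normalized on $\Si_0$, the lapse is allowed to drift, and $\omb$ is kept out of the main estimates. The Bianchi equations without $\alpha,\underline\alpha$, and the mixed norms suited to them, come from \cite{LR1,LR2,Luk}. The mass aspect functions go back to \cite{CK}.

We add two observations. First, along the outgoing cones the linearized system is triangular, up to coefficients of size $\ep$ or $(|u|/v)^{1/2}$. Second, every other coupling, including the large ones due to Kerr, is absorbed by the bounded weight $\exp(2\La\sqrt{|u|/v})$. The standard energy then suffices, with no $r^p$ hierarchy and no last slice.

\subsection{Structure of the paper}
\begin{itemize}
\item Section \ref{prelim} contains the equations and the basic inequalities.
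\item Section \ref{secmain} gives the precise main theorem and deduces it from Theorems M0--M4.
\item Section \ref{seccurv} estimates the curvature, and Section \ref{secricci} the Ricci coefficients.
\item Section \ref{secinit} treats the initial data and the extension of the solution.
\item Appendix \ref{appsharp} proves Theorem \ref{sharp}, and Appendix \ref{appex} gives examples of rough data.
\end{itemize}

\section{Preliminaries}\label{prelim}

\subsection{Geometric set-up}
\subsubsection{Double null foliation}
Let
\[
\DD:=\{(u,v):u\le-1,\ u+v\ge0\},\qquad r:=v-u,\qquad x:=|u|/v .
\]
On $\DD$ we have $v\le r\le2v$ and $v^{-1}\le x\le1$. We look for a metric on $\DD\times\Ss$ of the form
\begin{equation}\label{metric}
\g=-4\Om^2\,du\,dv+r^2\ga_{AB}\big(d\theta^A-r^{-1}b^Adv\big)\big(d\theta^B-r^{-1}b^Bdv\big),
\end{equation}
with $\Si_0=\{u+v=0\}$. Thus $u$ and $v$ are the optical functions equal to $-r/2$ and $r/2$ on $\Si_0$, and the angular coordinates are constant along the ingoing generators. The level sets of $u$ are the outgoing cones $C_u$.

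Tensors tangent to the spheres are viewed as tensors on $\Ss$ depending on $(u,v)$. Norms $|\cdot|$, traces, contractions and the operators $\nab,\dv,\curl$ refer to $\ga$. The Gauss curvature of $\ga$ is $\K$, and $d$ is the differential on $\Ss$. A hat denotes the traceless part. As in \cite{CK}, $d_1\xi=(\dv\xi,\curl\xi)$, and $d_1^*(f,f')=-\nab f+{}^*\nab f'$ is its adjoint. The notation $f*f'$ stands for a linear combination, with constant coefficients, of contractions formed with $\ga^{\pm1}$ and the area form.

Let $e_3=\Om^{-1}\pr_u$ and $e_4=\Om^{-1}(\pr_v+r^{-1}b)$. With $\mathbf D$ the connection of $\g$, the Ricci coefficients are
\[
\chi_{AB}=\g(\mathbf D_Ae_4,\pr_B),\quad \underline\chi_{AB}=\g(\mathbf D_Ae_3,\pr_B),\quad
\eta_A=\tfrac12\g(\mathbf D_3e_4,\pr_A),\quad \etab_A=\tfrac12\g(\mathbf D_4e_3,\pr_A).
\]
We use the scale invariant derivatives
\[
D:=r\pr_v+\Lie_b,\qquad \Db:=r\pr_u ,
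\]
which commute with $d$, and the scale invariant unknowns
\begin{gather*}
X:=r^{-1}\Om\chi,\qquad \Xb:=r^{-1}\Om\underline\chi,\qquad Z:=X-\ga,\qquad \om:=D\log\Om,\qquad \omb:=\Db\log\Om,\\
\tau:=\tr X,\qquad \taub:=\tr\Xb,\qquad \kab:=\Om^{-2}\taub,\qquad W:=d\tau-\tau\etab,\\
B:=\dv X-d\tau,\qquad \Bb:=\dv\Xb-d\taub,\qquad \si:=\curl\eta=-\curl\etab,\\
\mu:=\K-\dv\eta,\qquad \mub:=\K-\dv\etab .
\end{gather*}
In Minkowski space $\ga=X=-\Xb$ is the round metric $\mathring\ga$.

\subsubsection{Geometry of Kerr spacetime}
We use the following known fact; see \cite{PI}, \cite{CN}, \cite{DHR} and \cite[Section 2.1]{ShenKerr}. For $|a|\le M$, the exterior of Kerr is $\mathbb R_t\times\mathbb R_{r_*}\times\Ss$. With $u=(t-r)/2$ and $v=(t+r)/2$, its metric on $\DD\times\Ss$ has the form \eqref{metric}, with smooth coefficients independent of $t$. Moreover $\Om_K-1$, $\ga_K-\mathring\ga$ and $b_K$ are $O(r^{-1}\log r)$ as $r\to\infty$, together with all their derivatives in $r\pr_r$ and in the angles.

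Since $r\ge2$ and $r^{-1}\log r\les v^{-1/2}\le x^{1/2}$ on $\DD$, we obtain the only properties of Kerr needed below. Here $\|\cdot\|_n$ is the $H^n(\Ss)$ norm.

\begin{proposition}\label{kerr}
The Kerr values of $\ga^{\pm1},\Om^{\pm1},b$ and of all the unknowns above are bounded on $\DD$ in every $H^n(\Ss)$. Furthermore
\[
\|(Z_K,\om_K)\|_2+\|b_K\|_3\les x^{1/2}.
\]
\end{proposition}

\subsection{Null structure equations}
For a $1$--form $\xi$ and symmetric $2$--tensors $U,U'$, put
\begin{align*}
S[\xi]_{AB}&:=\nab_A\xi_B+\nab_B\xi_A+2\xi_A\xi_B-\K\ga_{AB},\\
Q(U,U')&:=\tfrac12(\tr U)\widehat{U'}+\tfrac12(\tr U')\widehat U+(\widehat U\cdot\widehat{U'})\ga .
\end{align*}

\begin{proposition}\label{null}
A vacuum metric of the form \eqref{metric} satisfies $\eta+\etab=2d\log\Om$ and
\begin{align}
D\ga&=2Z, & \Db\ga&=2\Xb+2\ga,\label{ega}\\
D\tau&=\tau+2\om\tau-|X|^2, & \Db\kab&=-\kab-\Om^{-2}|\Xb|^2,\label{eray}\\
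D\eta&=B+\tau\etab, & \Db\etab&=\Bb+\taub\eta,\label{eeta}
\end{align}
as well as
\begin{align}
\Db b&=-b+2\Om^2(\eta-\etab)^\sharp,\label{eb}\\
\Db X&=X+\Om^2S[\eta]+Q(X,\Xb),\label{eX}\\
D\Xb&=\Om^2\big(S[\etab]-\tfrac12\kab\,\ga\big)+Q(Z,\Xb),\label{eXb}\\
\Db\tau&=-\tau-\tau\taub+2\Om^2(|\eta|^2-\mu),\qquad D\taub=\taub-\tau\taub+2\Om^2(|\etab|^2-\mub),\label{etau}\\
\Db\om&=-\om+\Om^2(\K+2\eta\cdot\etab-|\etab|^2)+\tfrac12(\tau\taub-X\cdot\Xb),\label{eom}\\
D\omb&=\omb+\Om^2(\K+2\eta\cdot\etab-|\eta|^2)+\tfrac12(\tau\taub-X\cdot\Xb).\label{eomb}
\end{align}
\end{proposition}

\begin{proof}
These are the null structure equations of \cite[Chapter 1]{Chr}, rescaled using $Dr=r$ and $\Db r=-r$. The curvature components $\beta,\underline\beta,\rho$ have been eliminated by the Codazzi and Gauss equations, which here read
\begin{gather*}
B=-r\Om\beta+(X-\tau\ga)\cdot\etab,\qquad \Bb=r\Om\underline\beta+(\Xb-\taub\ga)\cdot\eta,\\
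-r^2\Om^2\rho=\Om^2\K+\tfrac12(\tau\taub-X\cdot\Xb).
\end{gather*}
The equation for $\Xb$ first appears as $D\Xb=-\Xb+\Om^2S[\etab]+Q(X,\Xb)$. To obtain \eqref{eXb}, use $Q(\ga,\Xb)=\Xb-\frac12\taub\ga$.
\end{proof}

\subsection{Bianchi equations and renormalized quantities}
\begin{proposition}\label{bianchi}
Write $\mathcal Y[\xi]=(\eta,\etab)*(\nab\xi,\K,\xi*\xi)$. Then
\begin{align}
\Db B&=-\Om^2d_1^*(\K,\si)-B+\Om^2\mathcal Y[\eta]+X*\nab\Xb+\Xb*\nab X,\label{b1}\\
D(\K,\si)&=d_1B-(\tau-2)(\K,\si)+\big(0,\curl(\tau\etab)\big),\label{b2}\\
\Db(\K,-\si)&=d_1\Bb-(\taub+2)(\K,-\si)+\big(0,\curl(\taub\eta)\big),\label{b3}\\
D\Bb&=-\Om^2d_1^*(\K,-\si)+\tfrac12d\taub+\Om^2\mathcal Y[\etab]+Z*\nab\Xb+\Xb*\nab X.\label{b4}
\end{align}
Moreover,
\begin{align}
D\mu&=-(\tau-2)\mu-\dv(\tau\etab)+2\dv(\widehat Z\cdot\eta),\label{emu}\\
\Db\mub&=-(\taub+2)\mub-\dv(\taub\eta)+2\dv(\widehat{\Xb}\cdot\etab),\label{emub}\\
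DW&=-W+(2\om-\tau+2)W-d|\widehat Z|^2+|X|^2\etab+\tau B.\label{eW}
\end{align}
\end{proposition}

\begin{proof}
A variation $\dot\ga=2U$ changes $\K$ by $\dv(\dv U-d\tr U)-\K\tr U$, and multiplies the area form by $\tr U$ to first order. Together with \eqref{ega} and the exterior derivative of \eqref{eeta}, this gives \eqref{b2} and \eqref{b3}.

Next, $\nab^A\nab_B\xi_A=\nab_B\dv\xi+\K\xi_B$ implies
\[
(\dv-d\tr)S[\xi]=-d_1^*(\K,\curl\xi)+2\K\xi+\xi*\nab\xi .
\]
Apply $\dv-d\tr$ to \eqref{eX} and \eqref{eXb}. Use $d\Om^2=\Om^2(\eta+\etab)$, and note that a variation $\dot\ga=2U$ changes $(\dv-d\tr)U'$ by $U*\nab U'+\nab U*U'$. Since $\nab Z=\nab X$, we obtain \eqref{b1} and \eqref{b4}.

For \eqref{emu}, subtract from the first component of \eqref{b2} the identity
\[
D\dv\eta=\dv D\eta-2\dv(\widehat Z\cdot\eta)-(\tau-2)\dv\eta .
\]
The terms $\dv B$ cancel. The proof of \eqref{emub} is the same.

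Finally, $D\etab=2d\om-B-\tau\etab$. With \eqref{eray}, the terms in $d\om$ cancel and
\[
DW=(1+2\om)W-d|X|^2+(|X|^2+\tau^2)\etab+\tau B .
\]
Inserting $d|X|^2=d|\widehat Z|^2+\tau W+\tau^2\etab$ gives \eqref{eW}.
\end{proof}

\subsection{Estimates on the spheres}
From now on $O^I$ acts on tensors by Lie derivatives, and $\|f\|_n^2:=\sum_{|I|\le n}\|O^If\|^2_{L^2(\mathring\ga)}$. This is equivalent to the usual $H^n$ norm. Recall that $H^2(\Ss)\subset L^\infty$.

\begin{lemma}\label{calc}
Let $n\ge2$.
\begin{enumerate}
\item We have $\|ff'\|_n\les\|f\|_2\|f'\|_n+\|f\|_n\|f'\|_2$.
\item If $A=A_1\mathring\nab+A_0$ is a first order operator and $|I|\le n$, then
\[
\|[O^I,A]f\|_0\les(\|A_1\|_3+\|A_0\|_2)\|f\|_n+(\|A_1\|_{n+1}+\|A_0\|_n)\|f\|_2 .
\]
\item If $\|(\ga,\ga^{-1})\|_3\les1$, then for $1$--forms $\xi$ and symmetric $2$--tensors $U$,
\begin{align*}
\|\xi\|_{n+1}&\les\|d_1\xi\|_n+\|\xi\|_n+\|\ga\|_{n+1}\|\xi\|_2,\\
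\|U\|_{n+1}&\les\|\dv U\|_n+\|\tr U\|_{n+1}+\|U\|_n+\|\ga\|_{n+1}\|U\|_2 .
\end{align*}
\end{enumerate}
\end{lemma}

\begin{proof}
The first two statements follow from the Leibniz rule and the Moser inequality
\[
\|\pr^if\,\pr^jf'\|_{L^2}\les\|f\|_{L^\infty}\|f'\|_{i+j}+\|f\|_{i+j}\|f'\|_{L^\infty}.
\]
In the commutator it is applied to $\pr A_1$ and $f$, and to $A_0$ and $f$. The operators $d_1$ and $(\dv,d\tr)$ have uniformly injective symbols and Lipschitz principal coefficients. They therefore control the $H^1$ norm up to the $L^2$ norm. Apply this to $O^I\xi$ and $O^IU$, and use the second statement.
\end{proof}

\subsection{General Bianchi pairs}
Put $E_n[f]:=\sum_{|I|\le n}\int_{\Ss}|O^If|^2\,d\mathrm{vol}_\ga$.

\begin{lemma}\label{pair}
Assume $\|(\ga,\ga^{-1})\|_3\les1$. Let $P\in\{d_1,-d_1^*\}$, and suppose that
\begin{equation}\label{genpair}
\Db\phi=\Om P\psi+F,\qquad D\psi=-\Om P^*\phi+G .
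\end{equation}
Then, for $n=2$,
\begin{align*}
r\pr_uE_n[\phi]+r\pr_vE_n[\psi]\les{}&(1+\|\Xb\|_2)\|\phi\|_n^2+(\|Z\|_2+\|b\|_3)\|\psi\|_n^2\\
&+\|\Om\|_3\|\phi\|_n\|\psi\|_n+\|F\|_n\|\phi\|_n+\|G\|_n\|\psi\|_n .
\end{align*}
For $n>2$ the same holds after adding $C\|(\ga,b,\Om)\|_{n+1}\|(\phi,\psi)\|_2\|(\phi,\psi)\|_n$, where $C$ depends on $\|\Om\|_3$.
\end{lemma}

\begin{proof}
For a scalar $f$ we have $r\pr_v\int f=\int(Df+f\tr Z)$ and $r\pr_u\int f=\int(\Db f+(\taub+2)f)$. By \eqref{ega}, differentiating the inner product and the area form produces the terms with $\Xb$ and $Z$. Commute \eqref{genpair} with $O^I$. The commutators with $\Lie_b$, $\Om P$ and $\Om P^*$ are bounded by Lemma \ref{calc}. The principal terms are
\[
2\int\Om\big(O^I\phi\cdot PO^I\psi-O^I\psi\cdot P^*O^I\phi\big),
\]
and an integration by parts bounds them by $C\|d\Om\|_{L^\infty}\|\phi\|_n\|\psi\|_n$.
\end{proof}

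\subsection{Linearization procedure}
For any quantity $f$, let $f_K$ be its Kerr value at the same point of $\DD\times\Ss$. We set
\[
\ck f:=f-f_K,\qquad \ell:=\log\Om-\log\Om_K .
\]
Then $\Db\ck f=\ck{\Db f}$, $D\ck f=\ck{Df}-\Lie_{\ck b}f_K$ and $\ck{\nab f}=\nab\ck f+(\nab-\nab_K)f_K$.

We call $\nab X,\nab\Xb,\nab\eta,\nab\etab,B,\Bb,\K,\si$ the \emph{top order factors}. On the right sides in Propositions \ref{null} and \ref{bianchi}, each monomial contains at most one of them. We always place it last and use
\begin{equation}\label{telescope}
f_1\cdots f_n-(f_1\cdots f_n)_K=\sum_{j=1}^nf_1\cdots f_{j-1}\,\ck{f_j}\,(f_{j+1})_K\cdots(f_n)_K .
\end{equation}
A top order factor thus appears only linearized or at its Kerr value.

\section{Main theorem}\label{secmain}

\subsection{Fundamental norms}
Throughout, $\nu:=\frac{s-1}2\ge0$ and $\de:=\frac1{200}$.

\subsubsection{Initial data}
All the unknowns on $\Si_0$ are determined by $(g,k)$; see Section \ref{secM0}. On $\Si_0$, let
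\[
\langle f\rangle_n^2:=\sup_{R\ge2}\frac1R\int_R^{2R}r^{2\nu}\|f\|_n^2\,dr ,
\]
and
\[
\OO_{(0)}:=\sup_{\Si_0}r^\nu\Big(\|(\ck\ga,\ck b,\ell,\ck\tau,\ck\taub)\|_3+\|(\ck\eta,\ck\etab,\ck\mu,\ck\mub)\|_2\Big)+\langle\ck X,\ck\Xb\rangle_3+\langle\ck\om,\ck\K,\ck\si\rangle_2 .
\]
Assume $\OO_{(0)}\le\ep_0$. The quantities $X,\Xb,\om$ are then only square integrable in $r$. We record their size by the \emph{profile}
\[
\pp(v):=1+\ep_0^{-1}v^\nu\|(\ck X,\ck\Xb,\ck\om)\|_2(-v,v).
\]
On $\DD$ we write $\pp=\pp(v)$ and $\ppb=\pp(|u|)$. We have $\int_R^{2R}\pp^2\les R$ for $R\ge1$. Dyadic summation gives, for $1\le v'\le v$,
\begin{equation}\label{profile}
\int_1^v\Big(\frac zv\Big)^{-3/4}\pp(z)^2\,dz\les v,\qquad \int_{v'}^v\pp(z)\frac{dz}z\les1+\log\frac v{v'} .
\end{equation}

\subsubsection{The weight}
For a large constant $\La$, define
\[
w:=|u|^\nu e^{2\La\sqrt x}\ge1,\qquad |f|_n:=w\|f\|_n .
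\]
Since $r\ge v$, we have
\begin{equation}\label{weight}
r\pr_uw\le-\La x^{-1/2}w,\qquad r\pr_vw\le-\La x^{1/2}w .
\end{equation}

\subsubsection{Norms in the bootstrap region}
For $V>1$ and $0\le T\le V-1$, let $\KK=\KK(V,T):=\{(u,v)\in\DD:v\le V,\ u+v\le T\}$. The curvature is measured by
\begin{gather*}
\Phi:=|(\ck B,\ck\K,\ck\si)|_2,\qquad \Psi:=|(\Om\ck\K,\Om\ck\si,\Om^{-1}\ck\Bb)|_2,\\
\RR^2:=\sup_\KK\frac1v\Big(\int_{|u|}^v\Phi(u,v')^2dv'+\int_{-v}^u\Psi(u',v)^2du'\Big).
\end{gather*}
The other quantities are grouped by the direction in which they will be integrated, $\Db$ for $\OOb$ and $D$ for $\OO$:
\begin{align*}
\OOb&:=\sup_\KK\Big(|(\ck\ga,\ck b,\ck\kab)|_3+|(\ck\tau,\ck\etab,\ck\mub)|_2+\pp^{-1}|(\ck X,\ck\om)|_2\Big),\\
\OO&:=\sup_\KK\Big(|\ck W|_2+x^\de\big(|(\ck\eta,\ck\mu)|_2+|\ell|_3\big)+x^{5\de}\ppb^{-1}|\ck\Xb|_2\Big).
\end{align*}
Finally, $\NN:=\RR+\OO+\OOb$.

\subsection{Smallness constants}
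Implicit constants depend only on $M,a,r_0,s$, unless we say otherwise. In particular they do not depend on $V,T,\La$ or $\ep$. We choose first $\La$ large, then the bootstrap constant $\ep$ small, and last $\ep_0\ll e^{-2\La}\ep$.

\subsection{Main theorem}
\begin{theorem}[Main theorem, second version]\label{main}
Let $|a|\le M$, let $r_0$ be arbitrary and let $s\ge1$. Let $(\Si_0,g,k)$ be smooth vacuum data with $\OO_{(0)}\le\ep_0$, where $\ep_0$ is small enough. Then the future development is $\DD\times\Ss$ with a smooth metric \eqref{metric}, and the generators of all cones $C_u$, $u\le-1$, are future complete. There is $C=C(M,a,r_0,s)$ such that $\NN\le C\ep_0$ on $\DD$ and
\begin{gather}
\|(\ck\ga,\ck b,\ck\kab)\|_3+\|(\ck\tau,\ck\etab,\ck\mub)\|_2+\pp^{-1}\|(\ck X,\ck\om)\|_2\le C\ep_0|u|^{-\nu}x^{\min(\nu,1/4)},\label{decay}\\
\|\ell\|_{L^\infty}\le C\ep_0|u|^{-\nu}(1+|\log x|).\label{lapse}
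\end{gather}
If $s>1$, the logarithm can be omitted.
\end{theorem}

For $s>1$, \eqref{decay} shows that the spheres converge to those of Kerr along each outgoing cone.

\subsection{Intermediate results}
\begin{MO}
If $\min(\II_s,\JJ_s)$ is small enough, then $\OO_{(0)}\les\min(\II_s,\JJ_s)$.
\end{MO}

In Theorems M1--M4 we assume that $\OO_{(0)}\le\ep_0$, and we consider smooth solutions on $\KK$ satisfying
\begin{equation}\label{boot}
\NN\le\ep .
\end{equation}

\begin{MI}
We have $\RR\les e^{2\La}\ep_0+(\La^{-1/2}+\ep^{1/2})\NN$.
\end{MI}

\begin{MII}
We have $\OOb\les e^{2\La}\ep_0+(\La^{-1/2}+\ep)\NN$. The left side of \eqref{decay} is $\les(e^{2\La}\ep_0+\NN)|u|^{-\nu}x^{\min(\nu,1/4)}$.
\end{MII}

\begin{MIII}
We have $\OO\les e^{2\La}\ep_0+\OOb+\RR$.
\end{MIII}

\begin{MIV}
A smooth solution exists on $\KK(V,T)$ for small $T>0$. If it exists and satisfies \eqref{boot} for all $T<T_*$, then it extends smoothly to $\KK(V,T_*)$, and to a larger value of $T$ when $T_*<V-1$.
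\end{MIV}

\subsection{Proof of the main theorem}
Theorem \ref{first} follows from Theorems M0 and \ref{main}. We prove Theorem \ref{main}.

Fix $V$. The norm $\NN$ is continuous in $T$, and $\NN\les e^{2\La}\ep_0$ at $T=0$. While \eqref{boot} holds, Theorems M1--M3 give
\[
\NN\les e^{2\La}\ep_0+(\La^{-1/2}+\ep^{1/2})\NN .
\]
Our choice of constants yields $\NN\les e^{2\La}\ep_0$, and hence $\NN\le\ep/2$. By continuity and Theorem M4, the solution exists and obeys this bound on $\KK(V,V-1)$. By geometric uniqueness the solutions for different $V$ agree, so we obtain a solution on $\DD\times\Ss$. From here on $\La$ is fixed and is absorbed in $C$.

Estimate \eqref{decay} follows from Theorem M2. Next,
\begin{equation}\label{eell}
D\ell=\ck\om-\ck b\cdot d\log\Om_K .
\end{equation}
Integrating along the generators of $C_u$ and using \eqref{decay} and \eqref{profile} gives \eqref{lapse}. If $\nu>0$, the factor $x^{\min(\nu,1/4)}$ makes the dyadic sum converge, and there is no logarithm.

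The vectorfield $\Om^{-1}e_4$ is geodesic, so the affine parameter on $C_u$ is $\int\Om^2dv$. By \eqref{lapse}, $\Om^2\gtrsim x^{C\ep_0}$, and this integral diverges.

Finally, a future timelike curve leaving every compact subset of $\DD\times\Ss$ has $v\to\infty$. Its past meets $\Si_0$ in a set which is not relatively compact, so it has no endpoint in any globally hyperbolic development. Since $C_{-1}$ is the cone emanating from $\pr\Si_0$, we have constructed the whole future development. \qed

\section{Curvature estimates (Theorem M1)}\label{seccurv}

\subsection{Consequences of the bootstrap assumption}
\begin{lemma}\label{coef}
Under \eqref{boot}, we have for $|j|\le2$
\begin{gather}
\|(\ga,\ga^{-1},b,\tau,\kab)\|_3+\|(\etab,\mub,W)\|_2\les1,\qquad \|(Z,\om)\|_2+\|b\|_3\les\ep\pp+x^{1/2},\label{c1}\\
\|(\eta,\mu)\|_2\les x^{-\de},\qquad \|\Xb\|_2\les x^{-5\de}(1+\ep\ppb),\qquad \|(\Om^j,\taub)\|_3\les x^{-4\de},\label{c2}\\
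|\ck\tau|_3\les|\ck W|_2+\OOb,\qquad |\ck{\Om^j}|_3\les x^{-4\de}|\ell|_3,\qquad |\ck\taub|_3\les x^{-5\de}\NN .\label{c3}
\end{gather}
\end{lemma}

\begin{proof}
The bound for $\ck\tau$ follows from $d\ck\tau=\ck W+\tau\ck\etab+\ck\tau\,\etab_K$. The bounds not involving $\Om^j$ or $\taub$ then follow from $w\ge1$ and Proposition \ref{kerr}.

Integrating \eqref{eell} and using \eqref{profile}, we get $\|\ell\|_{L^\infty}\les\ep(1+|\log x|)$. Hence, for $|c|\le2$ and $\ep$ small,
\[
\|e^{c\ell}\|_3\les e^{2\|\ell\|_{L^\infty}}(1+\|\ell\|_3)^3\les x^{-4\de}.
\]
We conclude by writing $\Om^j=\Om_K^je^{j\ell}$, $e^{j\ell}-1=j\ell\int_0^1e^{cj\ell}dc$ and $\taub=\Om^2\kab$.
\end{proof}

We introduce
\[
\Phi_+:=\Phi+\pp\NN,\qquad \Psi_+:=\Psi+\ppb\NN,\qquad m:=x^{-1/8}=x^{-25\de}.
\]

\begin{lemma}\label{top}
We have
\begin{gather}
|\ck X|_3\les\Phi+|\ck W|_2+\pp\OOb,\label{t1}\\
|\ck\etab|_3\les|(\ck\K,\ck\si)|_2+\OOb,\qquad |\ck\eta|_3\les|(\ck\K,\ck\si,\ck\mu,\ck\eta)|_2+\OOb,\label{t2}\\
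|\Om^{-1}\ck{\nab\Xb}|_2\les\Psi+x^{-9\de}\ppb\NN.\label{t3}
\end{gather}
In addition,
\begin{equation}\label{t4}
|(\ck X,\ck\eta,\ck\etab)|_3\les x^{-\de}\Phi_+,\qquad |(\ck\Xb,\ck\eta,\ck\etab)|_3+|(\ck\Bb,\ck\K,\ck\si)|_2\les x^{-5\de}\Psi_+ .
\end{equation}
\end{lemma}

\begin{proof}
For any of these tensors $f$, replacing $\nab_K$, $\dv_K$, $\curl_K$ by $\nab$, $\dv$, $\curl$ on $f_K$ makes an error $O(|\ck\ga|_3)$ in $|\cdot|_2$. Replacing $\tr_K$ by $\tr$ makes the same error in $|\cdot|_3$. Up to these errors,
\begin{gather*}
\dv\ck X=\ck B+d\ck\tau,\qquad \tr\ck X=\ck\tau,\qquad \dv\ck\Xb=\ck\Bb+d\ck\taub,\qquad \tr\ck\Xb=\ck\taub,\\
d_1\ck\eta=(\ck\K-\ck\mu,\ck\si),\qquad d_1\ck\etab=(\ck\K-\ck\mub,-\ck\si).
\end{gather*}
Lemma \ref{calc} and \eqref{c3} give \eqref{t1} and \eqref{t2}. They also give \eqref{t4}, because $|(\ck\Bb,\ck\K,\ck\si)|_2\les x^{-4\de}\Psi$ by \eqref{c2}.

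For \eqref{t3}, apply Lemma \ref{calc} to $U=\Om^{-1}\ck\Xb$. The principal term of $\dv U$ is $\Om^{-1}\ck\Bb$, which is bounded by $\Psi$ with no loss. All other terms, and the difference $\nab U-\Om^{-1}\ck{\nab\Xb}$, are bounded by
\[
\|\Om^{-1}\|_3\big(|\ck\Xb|_2+|\ck\taub|_3+|\ck\ga|_3\big)\les x^{-9\de}\ppb\NN .\qedhere
\]
\end{proof}

\begin{remark}\label{rule}
We estimate products by \eqref{telescope} and the algebra property of $H^2$, or of $H^3$. Each term below has at most five factors whose bound contains a negative power of $x$, and each such factor loses at most $x^{-5\de}$. (The loss in \eqref{t3} counts as two.) The total loss is therefore at most $m$. Apart from this, a factor $X$, $Z$ or $\om$ costs $\pp$, and a factor $\Xb$ costs $\ppb$. A linearized top order factor $\ck{\nab f}$ is bounded by $|\ck f|_3+\OOb$, and then by Lemma \ref{top}.
\end{remark}

For $(u,v)\in\KK$, let $\triangle:=\{(u',v')\in\DD:u'\le u,\ v'\le v\}\subset\KK$.

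\begin{lemma}\label{bulk}
We have $\int_{-v}^u\Psi_+^2\,du'\les v\NN^2$ and
\[
\iint_\triangle\big(x^{-3/4}\ppb^2\Phi_+^2+\pp^2\Psi_+^2\big)\frac{du'dv'}{v'}\les v\NN^2 .
\]
\end{lemma}

\begin{proof}
The first bound follows from the definition of $\RR$ and \eqref{profile}. It shows that the integral of the second term is $\les\NN^2\int_1^v\pp^2\les v\NN^2$.

For the first term, consider the part of $\triangle$ where $R/2\le v'\le R$, with $R=2^{-j}v$. There $x\simeq|u'|/R$. For fixed $u'$, the integral of $\Phi_+^2\,dv'/v'$ is $\les\NN^2$. By \eqref{profile}, the remaining integral in $u'$ is $\les R$. Now sum over $j\ge0$.
\end{proof}

\subsection{The two Bianchi pairs}
The pairs
\[
(\phi_1,\psi_1):=\big(\ck B,\ \Om(\ck\K,\ck\si)\big),\qquad (\phi_2,\psi_2):=\big((\ck\K,-\ck\si),\ \Om^{-1}\ck\Bb\big)
\]
satisfy \eqref{genpair}, with $P=-d_1^*$ and $P=d_1$ respectively. Let $F_i,G_i$ be the source terms.

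\begin{proposition}\label{sources}
For $i=1,2$,
\[
|F_i|_2\les m(\ppb\Phi_++\pp\Psi_+),\qquad |G_i|_2\les(\ep\pp+x^{1/2})\Psi+m\ppb\Phi_+ .
\]
\end{proposition}

\begin{proof}
The terms in which $\ck\ga$, $\ck b$ or $\ck{\Om^2}$ multiplies derivatives of Kerr quantities, coming from the linearization of $d_1$, $\Om^2d_1^*$ and $D$, are $\les m\NN$. We list the others, using Remark \ref{rule}.

\emph{The term $F_1$.} Moving $\Om$ inside $d_1^*$ in \eqref{b1} produces $\Om\,d\Om*(\ck\K,\ck\si)$. This term and the linearizations of $B$ and $\Om^2\mathcal Y[\eta]$ are $\les m\Phi_+$. By \eqref{t4}, the linearization of $X*\nab\Xb$ is $\les m\pp\Psi_+$, and that of $\Xb*\nab X$ is $\les m\ppb\Phi_+$.

\emph{The term $F_2$.} Moving $\Om$ in \eqref{b3} produces $d\Om*\psi_2$, which is $\les m\Psi$. The linearizations of $(\taub+2)(\K,\si)$ and $\curl(\taub\eta)$ are $\les m\Phi_+$.

\emph{The term $G_1$.} By \eqref{b2} and $D\Om=\om\Om$, it contains $(\om-\tr Z)\psi_1$. This is $\les(\ep\pp+x^{1/2})\Psi$ by \eqref{c1}. The terms $\Om\,\ck\tau\,(\K_K,\si_K)$ and $\Om\,\ck{\curl(\tau\etab)}$ are $\les m\Phi_+$.

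\emph{The term $G_2$.} By \eqref{b4}, it contains $-\om\psi_2$ and $Z*\Om^{-1}\ck{\nab\Xb}$. By \eqref{c1} and \eqref{t3}, these are
\[
\les(\ep\pp+x^{1/2})\Psi+m\ppb\pp\NN .
\]
Here it is essential that \eqref{t3} has no loss in front of $\Psi$. The rest of the linearization of $Z*\nab\Xb$, and the linearizations of $d\taub$ and $\Om^2\mathcal Y[\etab]$, are $\les m\Phi_+$ after multiplication by $\Om^{-1}$. That of $\Xb*\nab X$ is $\les m\ppb\Phi_+$.
\end{proof}

\subsection{End of the proof of Theorem M1}
Let $\mathcal E:=w^2(E_2[\phi_1]+E_2[\phi_2])\simeq\Phi^2$ and $\underline{\mathcal E}:=w^2(E_2[\psi_1]+E_2[\psi_2])\simeq\Psi^2$. Lemmas \ref{pair} and \ref{coef}, Proposition \ref{sources} and \eqref{weight} give, for some $c>0$ independent of $\La$,
\begin{align*}
r\pr_u\mathcal E+r\pr_v\underline{\mathcal E}&+c\La\big(x^{-1/2}\Phi^2+x^{1/2}\Psi^2\big)\\
&\les m(\ppb\Phi_++\pp\Psi_+)\Phi+m\ppb\Phi_+\Psi+(\ep\pp+x^{1/2})\Psi^2 .
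\end{align*}
For $\La$ large, the term $x^{1/2}\Psi^2$ is absorbed on the left. We apply Young's inequality to the first two terms and absorb the parts containing $x^{-1/2}\Phi^2$ and $x^{1/2}\Psi^2$. Since $x^{1/2}m^2\le1$ and $x^{-1/2}m^2=x^{-3/4}$, we are left with
\[
r\pr_u\mathcal E+r\pr_v\underline{\mathcal E}\les(\La^{-1}+\ep)\big(x^{-3/4}\ppb^2\Phi_+^2+\pp^2\Psi_+^2\big).
\]
Divide by $r$ and integrate over $\triangle$. The boundary term on $\Si_0$ is $\les e^{4\La}\ep_0^2v$, by dyadic summation of the bound $\OO_{(0)}\le\ep_0$. Lemma \ref{bulk} yields
\[
\int_{|u|}^v\Phi^2dv'+\int_{-v}^u\Psi^2du'\les v\big(e^{4\La}\ep_0^2+(\La^{-1}+\ep)\NN^2\big).
\]
This proves Theorem M1. \qed

\section{Ricci coefficients estimates (Theorems M2 and M3)}\label{secricci}

\subsection{Ingoing transport (Theorem M2)}
Let $(f,n)$ be one of
\[
(\ck\ga,3),\ (\ck b,3),\ (\ck\kab,3),\ (\ck\tau,2),\ (\ck\etab,2),\ (\ck\mub,2),\ (\pp^{-1}\ck X,2),\ (\pp^{-1}\ck\om,2).
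\]
Note that $\Db\pp=0$. We claim that
\begin{equation}\label{insource}
|\Db f|_n\les m(1+\ep\ppb)\Psi_+ .
\end{equation}

For $\ck\ga$ and $\ck b$, this follows from \eqref{ega}, \eqref{eb} and the second bound in \eqref{t4}. For $\ck\kab$ we use \eqref{eray}. The only term quadratic in $\ck\Xb$ is $\Om^{-2}\ck\Xb*\ck\Xb$, and Lemma \ref{calc} gives
\[
|\ck\Xb*\ck\Xb|_3\les\|\ck\Xb\|_2|\ck\Xb|_3\les\ep x^{-10\de}\ppb\Psi_+ .
\]

For the other five quantities we use \eqref{etau}, \eqref{eeta}, \eqref{emub}, \eqref{eX} and \eqref{eom}. The top order factors which occur are $\K,\Bb,\nab\eta,\nab\etab,\nab\Xb$. Their linearizations, and $\ck\Xb$ itself, are $\les x^{-5\de}\Psi_+$. Each monomial contains at most one factor $\Xb$, and \eqref{c2} applies to it when it is not linearized. The factors $X$ and $\om$ occur only in \eqref{eX} and \eqref{eom}, at most once per monomial. Their cost is cancelled by the division by $\pp$. This proves \eqref{insource}.

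Let $x'=|u'|/v\ge x$. Then
\[
\frac{w(u,v)}{w(u',v)}=\Big(\frac x{x'}\Big)^\nu e^{-2\La(\sqrt{x'}-\sqrt x)} .
\]
Integrate \eqref{insource} from $\Si_0$, where $|f|_n\les e^{2\La}\ep_0$. By the Cauchy--Schwarz inequality and Lemma \ref{bulk},
\begin{equation}\label{inint}
|f|_n\les e^{2\La}\ep_0x^\nu+\NN\Big(\int_x^1\Big(\frac x{x'}\Big)^{2\nu}e^{-4\La(\sqrt{x'}-\sqrt x)}x'^{-1/4}\big(1+\ep^2\pp(x'v)^2\big)dx'\Big)^{1/2}.
\end{equation}
We have $\int_x^1e^{-4\La(\sqrt{x'}-\sqrt x)}x'^{-1/2}dx'\le(2\La)^{-1}$. Together with \eqref{profile}, this bounds the integral in \eqref{inint} by $C(\La^{-1}+\ep^2)$, which is the first assertion of Theorem M2.

For the second, let $\nu'=\min(\nu,\frac14)$. Drop the exponential and use $(x/x')^{2\nu}\le x^{2\nu'}x'^{-1/2}$. By \eqref{profile}, the integral is $\les x^{2\nu'}$. \qed

\subsection{Outgoing transport (Theorem M3)}
Put $\MM:=e^{2\La}\ep_0+\OOb+\RR$ and $H:=\pp(\Phi+\pp\MM)$.

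\begin{lemma}[Evolution lemma]\label{evol}
Let $(\lambda,\theta)$ be one of $(1,0)$, $(0,\de)$, $(0,5\de)$. If
\begin{equation}\label{outhyp}
|Df+\lambda f|_2\les(\ep\pp+x^{1/2})|f|_2+x^{-\theta}H,
\end{equation}
then $|f|_2(u,v)\les x^{-\theta}\big(|f|_2(u,|u|)+\MM\big)$.
\end{lemma}

\begin{proof}
By Lemma \ref{calc} and an integration by parts, the term $\Lie_b$ in $D$ contributes at most $C\|b\|_3\|f\|_2$ to $r\pr_v\|f\|_2$. Using \eqref{c1} and \eqref{weight}, we get
\[
r\pr_v|f|_2\le\big(-\lambda+C\ep\pp+(C-\La)x^{1/2}\big)|f|_2+Cx^{-\theta}H .
\]
We may assume $\La\ge C$. By \eqref{profile}, for $\ep$ small, the Gronwall factor between $v'$ and $v$ is $\les(v'/v)^{\lambda-\de/2}$. Since $(|u|/v')^{-\theta}=x^{-\theta}(v'/v)^\theta$, we obtain
\[
|f|_2(u,v)\les x^{\lambda-\de/2}|f|_2(u,|u|)+x^{-\theta}\int_{|u|}^v\Big(\frac{v'}v\Big)^{\lambda+\theta-\de/2}H\,\frac{dv'}{v'} .
\]
On each dyadic interval, $\int H\,dv'/v'\les\MM$ by the Cauchy--Schwarz inequality. The sum converges because $\lambda+\theta-\de/2>0$.
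\end{proof}

We apply the lemma to $W,\eta,\ell,\mu,\Xb$, in this order. Each step uses only $\OOb$, $\RR$ and the preceding steps. In all cases $\Lie_{\ck b}f_K$ is $\les\OOb$.

\medskip\noindent\textbf{Step 1: $\ck W$.} We linearize \eqref{eW}. The term $(2\om-\tr Z)\ck W$ is bounded by the first term in \eqref{outhyp}. Since $d|\widehat Z|^2=Z*\nab X$, \eqref{c1} and \eqref{t1} bound its linearization by
\[
C(\ep\pp+x^{1/2})\big(|\ck W|_2+\Phi+\pp\OOb\big)+C\pp\OOb .
\]
The term $(2\ck\om-\ck\tau)W_K$ and the linearizations of $|X|^2\etab$ and $\tau B$ are $\les\Phi+\pp^2\OOb$. Thus \eqref{outhyp} holds with $(\lambda,\theta)=(1,0)$. With \eqref{c3} and \eqref{t1}, we conclude that
\begin{equation}\label{s1}
|\ck W|_2+|\ck\tau|_3\les\MM,\qquad |\ck X|_3\les\Phi+\pp\MM .
\end{equation}

\noindent\textbf{Step 2: $\ck\eta$ and $\ell$.} By \eqref{eeta} and \eqref{eell}, $|D\ck\eta|_2+|D\ell|_2\les\Phi+\pp\OOb$. We use $(\lambda,\theta)=(0,\de)$, and then $2d\ell=\ck\eta+\ck\etab$ and \eqref{c3}. This gives
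\begin{equation}\label{s2}
|\ck\eta|_2+|\ell|_3\les x^{-\de}\MM,\qquad |\ck{\Om^2}|_3\les x^{-5\de}\MM .
\end{equation}

\noindent\textbf{Step 3: $\ck\mu$.} We linearize \eqref{emu}. The term $(\tr Z)\ck\mu$ is bounded by the first term in \eqref{outhyp}. By \eqref{t2} and \eqref{s1}, $\ck\tau\mu_K$ and the linearization of $\dv(\tau\etab)$ are $\les\Phi+\MM$. The last term of \eqref{emu} is $Z*\nab\eta+\eta*\nab X$. By \eqref{t2}, \eqref{s1} and \eqref{s2}, its linearization is
\[
\les(\ep\pp+x^{1/2})\big(|\ck\mu|_2+\Phi+x^{-\de}\MM\big)+x^{-\de}(\Phi+\pp\MM).
\]
Hence \eqref{outhyp} holds with $(\lambda,\theta)=(0,\de)$, and $|\ck\mu|_2\les x^{-\de}\MM$.

\medskip\noindent\textbf{Step 4: $\ck\Xb$.} We linearize \eqref{eXb}. The term $Q(Z,\ck\Xb)$ is bounded by the first term in \eqref{outhyp}, and the rest of the linearization of $Q(Z,\Xb)$ is $\les\pp\OOb$. By \eqref{c2}, \eqref{t2} and \eqref{s2}, the linearization of $\Om^2(S[\etab]-\frac12\kab\ga)$ is $\les x^{-5\de}(\Phi+\MM)$. So \eqref{outhyp} holds with $(\lambda,\theta)=(0,5\de)$. By the definition of the profile, $|\ck\Xb|_2(u,|u|)\le e^{2\La}\ep_0\ppb$. Therefore $|\ck\Xb|_2\les x^{-5\de}\ppb\MM$.

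\medskip
In Steps 1--3 the initial values are $\les e^{2\La}\ep_0$. The four steps give $\OO\les\MM$, which is Theorem M3. \qed

\section{Initialization and extension (Theorems M0 and M4)}\label{secinit}

\subsection{Control of the initial data (Theorem M0)}\label{secM0}
The operator $\mathcal T:=D-\Db$ is tangent to $\Si_0$, where it equals $2r\pr_r+\Lie_b$. Restricting \eqref{metric} to $\Si_0$ gives
\[
g=\Om^2dr^2+r^2\ga_{AB}\Big(d\theta^A-\frac{b^A}{2r}dr\Big)\Big(d\theta^B-\frac{b^B}{2r}dr\Big),
\]
so $\Om,\ga,b$ are smooth pointwise functions of $g$. Let $N=\frac12(e_4-e_3)$, and let $k$ be taken with respect to the future normal $\frac12(e_4+e_3)$. Then
\begin{equation}\label{data}
\begin{aligned}
X-\Xb&=\tfrac12\mathcal T\ga+2\ga,& \om-\omb&=\mathcal T\log\Om,& \eta+\etab&=2d\log\Om,\\
X+\Xb&=2r^{-1}\Om\,k|_{T\Ss},& \om+\omb&=2r\Om\,k(N,N),& \eta-\etab&=-2k(N,\cdot).
\end{aligned}
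\end{equation}
Every quantity in $\OO_{(0)}$ involves at most four derivatives of $g$ and three of $k$. Hence $\OO_{(0)}\les\JJ_s$ when $\JJ_s$ is small.

Now let $\II_s$ be small. By \eqref{Is},
\[
\langle g-g_K\rangle_5+\langle r\pr_r(g-g_K)\rangle_4+\langle r(k-k_K)\rangle_4\les\II_s .
\]
The Sobolev inequality in $r$ on each interval $[R,2R]$ gives $r^\nu\|g-g_K\|_4\les\II_s$. By Lemma \ref{calc}, the Moser estimate for compositions and \eqref{data},
\begin{equation}\label{d1}
\sup r^\nu\big(\|(\ck\ga,\ck b,\ell)\|_4+\|\ck\K\|_2\big)+\langle\ck X,\ck\Xb,\ck\om,\ck\omb,\ck\eta,\ck\etab\rangle_4+\langle\ck\K\rangle_3\les\II_s .
\end{equation}

It remains to bound $\ck\tau,\ck\taub,\ck\eta$ in $H^3$ on each sphere. For this we use the constraint equations, which by Proposition \ref{null} take the form
\begin{align*}
\mathcal T\tau&=2\tau+2\om\tau-|X|^2+\tau\taub+2\Om^2(\mu-|\eta|^2),\\
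\mathcal T\taub&=2\taub-2\omb\,\taub+|\Xb|^2-\tau\taub-2\Om^2(\mub-|\etab|^2),\\
\mathcal T\eta&=B+\Bb+\tau\etab+\taub\eta-2d\omb .
\end{align*}
The right sides are at most quadratic in quantities which \eqref{d1} controls in $L^2(dr/r;H^3)$. Their coefficients are controlled in $L^\infty H^3$. The same is true of $\Lie_b(\tau,\taub,\eta)$. Subtracting the Kerr equations, we find
\[
\int_R^{2R}\Big(\|(\ck\tau,\ck\taub,\ck\eta)\|_3+\|r\pr_r(\ck\tau,\ck\taub,\ck\eta)\|_3\Big)\frac{dr}r\les R^{-\nu}\II_s .
\]
Thus $r^\nu\|(\ck\tau,\ck\taub,\ck\eta)\|_3\les\II_s$. By \eqref{d1}, the same bound follows for $\ck\etab=2d\ell-\ck\eta$ in $H^3$, and for $\ck\mu,\ck\mub$ in $H^2$. This proves Theorem M0. \qed

\subsection{Extension argument (Theorem M4)}
\noindent\textbf{Step 1: local existence.} Consider smooth vacuum data on a compact slice $\{u+v=T,\ u\le-1,\ v\le V\}$. Extend them smoothly across the boundary, without regard to the constraints, and solve the reduced equations in wave gauge for a short time \cite{CB}. The solution is vacuum in the domain of dependence of the original slice. By compactness, the optical functions $u,v$ and the transported angular coordinates are smooth for a short time. This gives a solution of the form \eqref{metric} on a thin slab $T\le u+v\le T'$, $u\le-1$, $v\le V$.

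On the slice, \eqref{data} determines
\[
\mathcal U:=(\ga,b,\log\Om,X,\Xb,\om,\omb,\eta,\etab).
\]
Each component of $\mathcal U$ has an equation in $D$ or in $\Db$, and $D-\Db$ is tangent to the slice. So all transversal derivatives are determined as well. The new solution therefore joins smoothly to any solution which is smooth up to the slice from the past.

It is thus enough to bound every derivative of $\mathcal U$ on $\KK(V,T)$, uniformly for $T<T_*$. In the rest of this section, constants may depend on $V$, on the data and on the order of differentiation, but not on $T$.

\medskip\noindent\textbf{Step 2: angular derivatives.} We work with the equations themselves, not with their linearizations. For $n\ge2$, let
\begin{gather*}
p_n:=1+\|(\ga,b,\kab)\|_{n+1}+\|(\log\Om,\tau,W,X,\Xb,\om,\eta,\etab,\mu,\mub)\|_n,\\
\Phi_n:=\|(B,\K,\si)\|_n,\qquad \Psi_n:=\|(\Om\K,\Om\si,\Om^{-1}\Bb)\|_n .
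\end{gather*}
On $\KK$ we have $x\ge V^{-1}$, and $\pp$ is bounded because the data are smooth. Hence \eqref{boot} bounds $p_2$, $\int\Phi_2^2\,dv$ and $\int\Psi_2^2\,du$.

The identities for $d\log\Om$ and $W$ give $\|(\Om^{\pm1},\tau,\taub)\|_{n+1}\les p_n$. By Lemma \ref{calc},
\[
\|(X,\eta,\etab)\|_{n+1}\les\Phi_n+p_n,\qquad \|(\Xb,\eta,\etab)\|_{n+1}+\|(\Bb,\K,\si)\|_n\les\Psi_n+(1+\Psi_2)p_n .
\]
Each entry of $p_n$ has the transport equation used in Section \ref{secricci}. The $\Db$--equations contain no factor $B$ or $\nab X$, and the $D$--equations contain no factor $\Bb$ or $\nab\Xb$. By Lemma \ref{calc}, the norm of each entry therefore satisfies one of
\[
\pr_u\|\cdot\|\les\Psi_n+(1+\Psi_2)p_n,\qquad \pr_v\|\cdot\|\les\Phi_n+(1+\Phi_2)p_n .
\]
In the same way, Lemma \ref{pair} gives energies $\mathcal E_n\simeq\Phi_n^2$ and $\underline{\mathcal E}_n\simeq\Psi_n^2$ with
\[
\pr_u\mathcal E_n+\pr_v\underline{\mathcal E}_n\les(\Phi_n+\Psi_n)\big(\Phi_n+\Psi_n+(1+\Phi_2+\Psi_2)p_n\big).
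\]

For $\lambda$ large, let $\mathsf P$ be the supremum of $e^{-\lambda(u+v)}p_n$. Let $\mathsf F$ be the supremum of the $L^2_v$ norms of $e^{-\lambda(u+v)}\Phi_n$ and the $L^2_u$ norms of $e^{-\lambda(u+v)}\Psi_n$. Both are finite for $T<T_*$. The transport inequalities and the Cauchy--Schwarz inequality give
\[
\mathsf P\les1+\lambda^{-1/2}(\mathsf F+\mathsf P).
\]
The energy inequality and Young's inequality give
\[
\mathsf F^2\les1+\lambda^{-1}\mathsf P^2\iint_\KK(1+\Phi_2+\Psi_2)^2\les1+\lambda^{-1}\mathsf P^2 .
\]
For $\lambda$ large, $\mathsf P$ is bounded uniformly in $T$. Using also \eqref{eomb}, we conclude that all angular derivatives of $\mathcal U$ are bounded.

\medskip\noindent\textbf{Step 3: the other derivatives.} Proposition \ref{null} and $\eta+\etab=2d\log\Om$ express $\pr_u$ of every component of $\mathcal U$ except $\Xb,\omb$ in terms of angular derivatives of $\mathcal U$. They do the same for $\pr_v$ of every component except $X,\om,b$.

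Suppose that all derivatives of order less than $j$ in $(u,v)$, and of any angular order, are bounded. At order $j$, only $\pr_v^j(X,\om,b)$ and $\pr_u^j(\Xb,\omb)$ then remain. The right sides of \eqref{eb}, \eqref{eX} and \eqref{eom} contain no derivative of $X,\om,b$. Applying $\pr_v^j$ to them gives a linear system of ordinary differential equations in $u$ for $\pr_v^j(X,\om,b)$. Its coefficients and sources are bounded with all their angular derivatives. Likewise, \eqref{eXb} and \eqref{eomb} give a linear transport system along $D$ for $\pr_u^j(\Xb,\omb)$. Gronwall's inequality completes the induction and the proof of Theorem M4. \qed

\appendix
\section{Proof of Theorem \ref{sharp}}\label{appsharp}
For $k=0$ the constraints reduce to $R_g=0$. Let $e$ be the Euclidean metric and $L_h=-8\Delta_h+R_h$. The metric $\phi^4h$ is scalar flat exactly when $L_h\phi=0$. Step 1 uses the almost critical metrics of Beig and \'O Murchadha \cite{BO}. We then place infinitely many copies of such a metric in Schwarzschild.

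\medskip\noindent\textbf{Step 1: a sphere with negative mean curvature.} Let $\varphi=\zeta(y)\sin(Ny_3)$, where $\zeta\ne0$ is smooth and supported in the unit ball. For $t\in[0,1]$, put
\[
h_t=e^{2t\varphi}dy_1^2+e^{-2t\varphi}dy_2^2+dy_3^2 .
\]
Then $R_{h_1}=-2(\pr_3\varphi)^2+O(1)$, uniformly in $N$. For $N$ large, the quadratic form of $L_{h_1}$ is negative on a fixed cutoff function equal to $1$ on the unit ball.

Let $U=(1+|y|^2)^{-1/2}$. The metric $U^4h_t$ extends smoothly to $\mathbb S^3=\mathbb R^3\cup\{\infty\}$. The lowest eigenvalue $\lambda(t)$ of its conformal Laplacian is continuous, with $\lambda(0)>0>\lambda(1)$. Let $t_0$ be its first zero, and $\psi>0$ the normalized eigenfunction at $t_0$.

For $t<t_0$, the Green function $G_t$ with pole at $\infty$ is positive. A multiple $\phi_t$ of $UG_t$ satisfies $L_{h_t}\phi_t=0$ and $\phi_t\to1$ at infinity. Since the lowest eigenvalue is simple, $\lambda(t)G_t\to\psi(\infty)\psi$ in $L^2$ as $t\uparrow t_0$. By elliptic regularity the convergence also holds in $C^1_{loc}(\mathbb R^3)$.

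For $\rho>1$, the outward mean curvature of $\{|y|=\rho\}$ in $\phi_t^4h_t$ has the sign of $2/\rho+4\pr_\rho\log\phi_t$. As $t\uparrow t_0$, this tends to
\[
\frac2\rho+4\pr_\rho\log(U\psi)=-\frac2\rho+O(\rho^{-2}).
\]
Fix $\rho=\rho_*$ large, and then $t<t_0$ close to $t_0$, so that the mean curvature is negative. Write $h_*=h_t$ and $\phi_*=\phi_t$.

For $F$ bounded and harmonic on $\{|y|<2\}$, let $\mathcal SF$ be the decaying solution of $L_{h_*}\mathcal SF=-(L_{h_*}-L_e)F$. The right side is supported in the unit ball. Inverting the conformal Laplacian on $\mathbb S^3$, we obtain
\begin{equation}\label{scatter}
|\pr^\alpha\mathcal SF|\les_\alpha(1+|y|)^{-1-|\alpha|}\sup|F|,\qquad 1+\mathcal S1=\phi_* .
\end{equation}

\noindent\textbf{Step 2: superposition.} We use isotropic coordinates, again called $y$, in which $g_K=\phi_0^4e$ with $\phi_0=1+\frac M{2|y|}$. On $\Si_0$, the change to these coordinates preserves the norms in Theorem \ref{sharp} up to constants.

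Let $\kappa>0$ be small. Choose points $y_j$, $j\ge1$, with $|y_1|\ge M/\kappa$ and $|y_{j+1}|\ge4|y_j|$, so far out that the disjoint balls $U_j:=\{|y-y_j|<|y_j|/4\}$ lie in $\Si_0$. Put $\rho_j:=\kappa2^{-j}|y_j|$. In $U_j$, let $h$ have the components $h_*((y-y_j)/\rho_j)$, and let $h=e$ elsewhere. Let $\mathcal S_j$ be the corresponding translate and rescaling of $\mathcal S$. By \eqref{scatter},
\begin{equation}\label{far}
|y|^{|\alpha|}|\pr^\alpha\mathcal S_jF|\les_\alpha\kappa2^{-j}\sup_{U_j}|F|\qquad\text{outside }U_j .
\end{equation}
Consequently the system
\[
F_j=\phi_0+\sum_{i\ne j}\mathcal S_iF_i\quad\text{on }U_j
\]
is a contraction on uniformly bounded sequences of harmonic functions. Its solution satisfies $\sup_{U_j}|F_j-1|\les\kappa$.

Set $\phi:=\phi_0+\sum_j\mathcal S_jF_j$. In $U_j$ we have $\phi=F_j+\mathcal S_jF_j$, and elsewhere $\phi$ is harmonic. Thus $L_h\phi=0$. Outside the balls $U_j$, $\phi=\phi_0+O(\kappa)$. In $U_j$,
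\[
\phi=\phi_*\big((y-y_j)/\rho_j\big)+(F_j-1)+\mathcal S_j(F_j-1).
\]
The last two terms are $O(\kappa)$. They are also $O(\kappa)$ in $C^1$ on $\{|y-y_j|\le2\rho_*\rho_j\}$, in the rescaled variable. For $\kappa$ small, it follows that $\phi>0$, that $g:=\phi^4h$ is scalar flat, and that the spheres $S_j:=\{|y-y_j|=\rho_*\rho_j\}$ have negative outward mean curvature.

\medskip\noindent\textbf{Step 3: size of the data.} For $|\alpha|\le n$, \eqref{scatter} and \eqref{far} bound $|y|^{|\alpha|}|\pr^\alpha(g-g_K)|$ by $C\kappa$ outside the balls $U_j$, and by $C(2^j/\kappa)^n$ in $U_j$. The constants do not depend on the positions of the $y_j$. Choose $\kappa$ small, and then each $|y_j|$ so large that $C(2^j/\kappa)^n\le\ep f$ on $U_j$. This gives the first property. Moreover,
\[
\int_{U_j}\big(|\pr(g-g_K)|^2+|y|^{-2}|g-g_K|^2\big)\les\rho_j+\kappa^2|y_j|\les\kappa|y_j| ,
\]
which gives the second.

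\medskip\noindent\textbf{Step 4: the outgoing cones.} Let $\varrho$ be as in the theorem, and let $j$ be large. The maximum of $\varrho$ on the closed ball bounded by $S_j$ is attained at a point of $S_j$. There $S_j$ touches a level set of $\varrho$ from the inside, so that level set has negative mean curvature at this point. Since $k=0$, its outgoing null expansion is negative. By the Raychaudhuri equation, the generator through this point either is incomplete or reaches a focal point. This proves the third property. \qed

\section{Examples of rough data}\label{appex}
\begin{proposition}
Let $a=0$ and $\ep>0$. There are smooth vacuum data $(\Si_0,g,0)$ with $\II_1\le\ep$ for which $|\mathrm{Ric}(g)|$ exceeds any prescribed function of $r$ along a sequence tending to infinity.
\end{proposition}

\begin{proof}
We use the parabolic method of Bartnik \cite{Bartnik}. Let $\varrho$ be the Schwarzschild area radius, so that $g_K=A_0^2d\varrho^2+\varrho^2\mathring\ga$ with $A_0=(1-2M/\varrho)^{-1/2}\ge1$. Fix a smooth symmetric traceless endomorphism $J\not\equiv0$ of $T\Ss$. Let $f(\varrho)$ be any smooth function with $|f|+|\varrho f'|\le1$, and put
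\[
g=A^2d\varrho^2+\varrho^2\ga_\varrho,\qquad \ga_\varrho=\mathring\ga\big(e^{\kappa f(\varrho)J}\cdot,\cdot\big),
\]
with $\kappa$ small. The area form of $\ga_\varrho$ is independent of $\varrho$, and $R_g=0$ becomes
\[
2\varrho\pr_\varrho A=A^2\Delta_{\ga_\varrho}A+\big(1+\tfrac18|\varrho\pr_\varrho\ga_\varrho|^2\big)A-\K A^3 .
\]
This equation does not involve $f''$. For $\kappa=0$ it is solved by $A_0$, and the linearized right side is $A_0^2\mathring\Delta+1-3A_0^2$, where $1-3A_0^2\le-2$.

Solve it with $A=A_0$ on $\pr\Si_0$. As long as $\|A-A_0\|_7$ is small, the standard parabolic energy estimate gives
\[
\varrho\pr_\varrho\|A-A_0\|_7^2\le-\|A-A_0\|_7^2+C\kappa^2 .
\]
The solution is therefore global and smooth, and $\|A-A_0\|_7+\|\varrho\pr_\varrho(A-A_0)\|_5\les\kappa$. Hence $\II_1\les\kappa$, uniformly in $f$.

The tangential part of $\mathrm{Ric}(g)$ equals $-\frac12\kappa A^{-2}f''J+O(\varrho^{-2})$. Our conditions on $f$ allow $f''$ to take arbitrarily large values along any sequence tending to infinity.
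\end{proof}

\end{document}
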